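\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,geometry}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\HH}{\mathcal{H}^2}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\let\phi\varphi

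\title[Collapsed surfaces with lower Ricci bounds]{The metric structure of collapsed surfaces with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An $\RCD(K,N)$ space of rectifiable dimension $2$ is a topological surface, by a theorem of Bru\`e and Deng. We determine its local geometry away from the boundary. Every interior point has a neighborhood that is biLipschitz to a planar domain, on which the measure is comparable to $\HH$. The tangent cone at such a point is unique and is a flat cone, and all but countably many interior points are regular. These results follow from the construction of isothermal coordinates, in which the trace of the Bakry--\'Emery inequality holds in the sense of distributions. They apply to all Ricci limit spaces of rectifiable dimension $2$.
\end{abstract}

\maketitle
\tableofcontents

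\section{Introduction}\label{sec:intro}

The subject of this paper is the local geometry of collapsed Ricci limit spaces and, more generally, of $\RCD(K,N)$ spaces $(X,d,\m)$. Outside an $\m$-null set, such a space is rectifiable of a single dimension $k\le N$ \cite{CN,BS}. Rectifiability says little about any open set, and three questions go back to the work of Cheeger--Colding \cite{CC}; see also \cite{Naber}. Is the Hausdorff dimension equal to $k$? Are the tangent cones metric cones, and are they unique? Does a regular point have a neighborhood that is homeomorphic, or even biLipschitz, to an open subset of $\R^k$?

The known answers depend on $k$.\\
$\bullet$ If $k=1$, then $X$ is isometric to an interval or a circle \cite{KL}.\\
$\bullet$ If $k\ge3$, a collapsed limit may contain no open subset that is a manifold \cite{HNW,Zhou}. In the noncollapsed case $k=N$, biLipschitz charts at regular points were recently announced in \cite{OAI}.\\
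$\bullet$ If $k=N=2$, then $X$ is an Alexandrov surface by Lytchak--Stadler \cite{LS} (and \cite{BGHZ}).\\
$\bullet$ If $k=2<N$, then $X$ may be a topological halfplane whose boundary has Hausdorff dimension larger than $2$, as shown by Pan--Wei \cite{PW}. Recently, Bru\`e--Deng \cite[Theorem 1.1]{BD} proved that $X$ is always a topological surface, possibly with boundary. Its interior, which we denote by $X^\circ$, contains the regular set.

The charts in \cite{BD} are built by a topological method and carry no metric information. To our knowledge, the three metric questions have remained open on $X^\circ$, even when $X$ is a closed surface. We answer all of them.

\begin{mainthm}\label{main:metric}
Let $(X,d,\m)$ be an $\RCD(K,N)$ space of rectifiable dimension $2$, where $N<\infty$. Then the following hold.\\
(1) Every $x\in X^\circ$ has a neighborhood that is biLipschitz homeomorphic to an open subset of $\R^2$ and on which $C^{-1}\HH\le\m\le C\HH$ for some $C$.\\
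(2) The tangent cone at every $x\in X^\circ$ is unique. It is the flat cone of some angle $\alpha(x)\in(0,2\pi]$, equipped with a multiple of $\HH$.\\
(3) The sum of $2\pi-\alpha(x)$ over any compact subset of $X^\circ$ is finite. In particular, $X^\circ$ has at most countably many singular points.
\end{mainthm}

Theorem \ref{main:metric} comes from a description of $d$ and $\m$ in coordinates. Below, $D$, $\Delta_0$ and $\di A$ are the gradient, Laplacian and area of the Euclidean plane.

\begin{mainthm}\label{main:conformal}
Let $X$ be as above, with $N>2$. Every point of $X^\circ$ has a neighborhood with a quasisymmetric chart in which
$$\HH=e^{2\phi}\di A,\qquad \m=\rho\,\HH=e^{2\psi}\di A,\qquad |\nabla f|=e^{-\phi}|Df|$$
for all Lipschitz functions $f$. The function $\ell=\log\rho$ is bounded and lies in $W^{1,2}$, and
\begin{equation}\label{eq:main}
-\Delta_0\psi\ \ge\ \frac{|D\ell|^2}{2(N-2)}+Ke^{2\phi}
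\end{equation}
as distributions. The measure $-\Delta_0\psi$ gives mass $2\pi-\alpha(x)$ to each point $x$.
\end{mainthm}

For a smooth weighted surface, \eqref{eq:main} is the trace of the Bakry--\'Emery inequality. Integrating it gives an area bound that is independent of $N$ and is attained by the round sphere.

\begin{cor}\label{cor:GB}
If, in addition, $X$ is compact and has no boundary, then $X$ has Hausdorff dimension $2$ and
$$K\,\HH(X)+\frac1{2(N-2)}\int_X|\nabla\ell|^2\di\HH+\sum_{x\in X}\bigl(2\pi-\alpha(x)\bigr)\le2\pi\chi(X).$$
\end{cor}

\begin{rem}
Theorem \ref{main:metric} fails at boundary points \cite{PW}, and it has no analog for collapsed spaces with $k\ge3$ \cite{HNW,Zhou}. The singular points can be dense, as on convex surfaces.
\end{rem}

\begin{quest}
Is every $\RCD(K,N)$ space of rectifiable dimension $2$ a Ricci limit space?
\end{quest}

Our starting point is an idea of Navarro--Pan--Zhu \cite{NPZ}. On an $\RCD(0,N)$ space with a circle action whose quotient is a ray, they recover a metric $\di r^2+f^2\di\theta^2$ and a measure $\sigma\di r\di\theta$. Using \cite{MR}, they then evaluate the distributional Bakry--\'Emery tensor in the radial and angular directions, and obtain
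\begin{equation}\label{eq:NPZ}
(f'/f)^2\le-(\log\sigma)'',\qquad (\sigma f'/f)'\le0 .
\end{equation}
Quadratic growth of the measure is critical for both inequalities. They use the first at a fixed point and the second at infinity to prove rigidity theorems. We use both at one point. If $f=r^a$ with $a\ge1$ and $\sigma=r^b$, then \eqref{eq:NPZ} gives $a^2\le b\le1$, so the measure must grow exactly quadratically. Without symmetry, we replace the radial coordinate by the heat kernel, and $\di\theta$ by a closed form that winds around the point. This yields the following.

\begin{thm}\label{thm:ahlfors}
Let $X$ be as in Theorem \ref{main:metric}. For every compact $E\subset X^\circ$ there is $C$ such that $C^{-1}r^2\le\m(B_r(x))\le Cr^2$ for all $x\in E$ and $r\le1$.
\end{thm}

We then recover the Riemannian metric and its distributional curvature bound, as is done in \cite{NPZ} under symmetry. The plan of uniformizing first and then studying the conformal factor is that of Lytchak--Stadler \cite{LS}. The difficulty in the collapsed case is that $\rho$ is only known to be bounded and measurable at that stage.

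\noindent\textbf{Organization of the paper.} Section \ref{sec:pre} collects the facts that we use about $\RCD$ spaces. Theorem \ref{thm:ahlfors} is proved in Section \ref{sec:ahlfors}. In Section \ref{sec:conformal}, we construct the coordinates and prove \eqref{eq:main}. Both of these sections begin with an outline. Section \ref{sec:proof} completes the proofs of Theorems \ref{main:metric} and \ref{main:conformal}.

\section{Preliminaries}\label{sec:pre}

Throughout, $X$ is an $\RCD(K,N)$ space of rectifiable dimension $2$. Increasing $N$ if necessary, we assume $N>2$. Unless stated otherwise, integrals are taken against $\m$, and constants may depend on $X$ and on the bounded set under consideration.

\subsection{RCD spaces}

We set $\theta(x,r)=r^{-2}\m(B_r(x))$. On a $2$-rectifiable set of full measure, $\rho(x)=\lim_{r\to0}\theta(x,r)/\pi$ exists in $(0,\infty)$ and $\m=\rho\HH$ \cite{AHT}. We put $\ell=\log\rho$. The tangent module has rank $2$ and agrees with the tangent bundle of this rectifiable set \cite{GP}. Its metric is denoted by $g$.

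We use the calculus of \cite{Gigli}. A \emph{test function} is a bounded Lipschitz $u\in D(\Delta)$ with $\Delta u\in W^{1,2}$. Test functions are dense in $D(\Delta)$, and $\hess\colon D(\Delta)\to L^2$ is continuous. A \emph{good cut-off function} is a compactly supported test function with values in $[0,1]$ and bounded Laplacian. These exist \cite{AMS}, so the calculus can be localized. Harmonic functions are locally test functions. By \cite[Theorem 3.3]{Han}, for a test function $u$ and a bounded $\xi\in W^{1,2}$ with $\xi\ge0$,
\begin{equation}\label{eq:bochner}
-\frac12\int\ip{\nabla\xi}{\nabla|\nabla u|^2}\ge\int\xi\Bigl(|\hess u|^2+\frac{(\Delta u-\tr\hess u)^2}{N-2}+\ip{\nabla u}{\nabla\Delta u}+K|\nabla u|^2\Bigr).
\end{equation}

Under measured Gromov--Hausdorff convergence, the rectifiable dimension is lower semicontinuous \cite{Kit}, and so is the Dirichlet energy on open sets. Functions with locally bounded values, gradients and Laplacians subconverge locally uniformly and strongly in $W^{1,2}_{loc}$ \cite{AH}. An $\RCD(0,N)$ space that carries a harmonic function with $|\nabla u|=1$ splits off a line \cite[Lemma 1.21]{ABS}.

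\subsection{Heat kernel}

Let $P_t$ be the heat flow, $p_t(x,y)=p_t^x(y)$ its kernel, and $q_t(x)=p_t(x,x)$. We have $|\nabla P_tu|\le e^{-Kt}P_t|\nabla u|$. For $t\le1$ and $V=\m(B_{\sqrt t}(x))$, the Gaussian bounds \cite{JLZ} give
\begin{equation}\label{eq:gauss}
p^x_t\ge\frac{e^{-d(x,\cdot)^2/3t}}{CV},\qquad p^x_t+\sqrt t\,|\nabla p^x_t|+t|\Delta p^x_t|\le\frac{Ce^{-d(x,\cdot)^2/5t}}{V}.
\end{equation}
Heat kernels converge when the spaces do \cite{AHT}. Hence, for a.e.\ $y$ and every $R$, as $s\to0$,
\begin{equation}\label{eq:short}
4\pi s\,q_s(y)\to\frac1{\rho(y)},\qquad \frac{s\,\partial_sq_s(y)}{q_s(y)}\to-1,\qquad \sup_{B_{R\sqrt s}(y)}\Bigl|\frac{q_s}{q_s(y)}-1\Bigr|\to0 .
\end{equation}
The second limit follows from the first, since $q_s(y)$ is convex in $s$. Finally, let $g_t=\int\nabla p_t^x\otimes\nabla p_t^x\di\m(x)$. By \cite{AHPT}, and \cite{BGHZ} in the noncompact case,
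\begin{equation}\label{eq:pullback}
s\,g_{s/2}/q_s\to g/2\quad\text{boundedly and locally in measure.}
\end{equation}

\subsection{Splitting maps}

Suppose that $r_n\to0$ and $(r_n^{-1}X,x_n)\to(\R^2,0)$. On the rescaled unit balls there are harmonic, $C(N)$-Lipschitz maps $U_n=(u_1,u_2)$ that converge to the identity and satisfy, for the normalized measures,
\begin{equation}\label{eq:split}
\int_{B_1(x_n)}\bigl(|\hess U_n|^2+|G-I|\bigr)\to0,\qquad G_{ik}=\ip{\nabla u_i}{\nabla u_k};
\end{equation}
see \cite{BPS}. We need the following standard consequence.

\begin{lem}\label{lem:goodset}
In this situation, for large $n$ there is a Borel set $E_n\subset B_{r_n/4}(x_n)$ with $\m(E_n)\ge\frac12\m(B_{r_n/4}(x_n))$ and $\HH(E_n)\le C(N)r_n^2$.
\end{lem}

\begin{proof}
We work in $r_n^{-1}X$. Let $E_n$ be the set where the maximal function of $|G-I|$ is at most $\delta$. If $\delta=\delta(N)$ is small, then $|U_n(y)-U_n(y')|\ge d(y,y')/2$ for all $y,y'\in E_n$ with $d(y,y')\le\delta$. Otherwise, let $\delta\to0$ and rescale by $d(y,y')$. The limit is a product $\R^2\times Z$ on which the limit map is the projection, and $Z$ is not a point. This contradicts \cite{Kit}. The bound on $\HH(E_n)$ follows, and the bound on $\m(E_n)$ is the weak maximal inequality.
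\end{proof}

\section{Quadratic volume growth at interior points}\label{sec:ahlfors}

\subsection{Statements and an outline}

\noindent\textbf{Goal:} We prove Theorem \ref{thm:ahlfors}.

\noindent\textbf{Step 1: Differentiating the density.} On a smooth weighted surface, $\dv b=\tr\nabla b+\ip{\nabla\ell}{b}$. We prove a weak form of this identity in Section \ref{subsec:density}.

\noindent\textbf{Step 2: The radial inequality.} In Section \ref{subsec:radial}, we apply \eqref{eq:bochner} to $\log p^x_t$ and use Step 1 to compute the trace of its Hessian. This bounds $\theta$ from above, even near the boundary.

\noindent\textbf{Step 3: The angular inequality.} In Section \ref{subsec:angular}, we apply \eqref{eq:bochner} to a closed form winding around an interior point. If the density at the point were small, this form would stay bounded near the point. That is impossible, because there are arbitrarily short loops around it.

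\subsection{Differentiating the density}\label{subsec:density}

A related formula is proved in \cite{BGHZ} under a lower bound on $\theta$, which we do not have yet. We use instead the commutator of a vector field with the heat flow, as in \cite{AT,BS}.

\begin{lem}\label{lem:density}
We have $\ell\in L^1_{loc}(\m)$. Let $b=\chi\nabla f$, where $\chi\in\Lip_c(X)$ and $f\in D(\Delta)$ is Lipschitz. If $\dv b$ is bounded, or if $\ell$ is bounded on the support of $\chi$, then
$$\int\ell\,\dv b=\int\tr\nabla b .$$
\end{lem}

\begin{proof}
\textbf{Claim:} For any $b=\chi\nabla f$ with $\chi$ and $f$ as above, $\ip b{\nabla\log q_s}\to\tr\nabla b-\dv b$ weakly in $L^2$ as $s\to0$.

For $0<r\le s/2$, let $\Psi_x(r)=\int p^x_r\ip b{\nabla p^x_{s-r}}$. For $r<s/2$, the semigroup property gives
$$\Psi_x(r)=\int p_{s/2}(x,z)\,\bigl(P_r\ip b{\nabla p^z_{s/2-r}}\bigr)(x)\di\m(z).$$
Since $q_s=\int(p^z_{s/2})^2\di\m(z)$, it follows that $2\Psi_x(r)\to\ip b{\nabla q_s}(x)$ in $L^2_{loc}$ as $r\to0$. Integration by parts gives $2\Psi_x(s/2)=-\int(p^x_{s/2})^2\dv b$ and $\Psi_x'(r)=-\int W_r^x$, where
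$$W_r^x=2\nabla^{\rm sym}b(\nabla p^x_r,\nabla p^x_{s-r})-\bigl(\ip{\nabla p^x_r}{\nabla p^x_{s-r}}+p^x_r\Delta p^x_{s-r}\bigr)\dv b .$$
Therefore
$$\ip b{\nabla q_s}(x)=\int k_s(x,y)\di\m(y),\qquad k_s(x,\cdot)=-(p^x_{s/2})^2\dv b+2\int_0^{s/2}W^x_r\di r .$$
Let $F=|\nabla b|+|\dv b|\in L^2$. By \eqref{eq:gauss},
$$\frac{|k_s(x,y)|}{q_s(x)}\le CF(y)\kappa_s(x,y),\qquad \kappa_s(x,y)=\int_0^{s/2}\frac{e^{-d(x,y)^2/5r}}{\m(B_{\sqrt r}(x))}\frac{\di r}{\sqrt{rs}} .$$
The integral of $\kappa_s$ in either variable is bounded, so $\ip b{\nabla\log q_s}$ is bounded in $L^2$. Now test against $\eta\in C_c(X)$. Replacing $\eta(x)/q_s(x)$ by $\eta(y)/q_s(y)$ in the double integral causes an error of at most
$$C\iint F(y)\,\kappa_s(x,y)\,\Bigl|\eta(x)-\eta(y)\frac{q_s(x)}{q_s(y)}\Bigr|\di\m(x)\di\m(y).$$
This tends to $0$ by \eqref{eq:short} and dominated convergence, as $q_s(x)/q_s(y)\le Ce^{Cd(x,y)/\sqrt s}$. By the semigroup property again,
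$$\int k_s(x,\cdot)\di\m(x)=-q_s\dv b+s\bigl(2\ip{\nabla b}{g_{s/2}}-(\tr g_{s/2}+\partial_sq_s)\dv b\bigr).$$
Dividing by $q_s$ and using \eqref{eq:short} and \eqref{eq:pullback} proves the claim.

The locally Lipschitz functions $-\log(4\pi sq_s)$ converge to $\ell$ a.e. Hence, for $h\in C^1(\R)$ with $h$ and $h'$ bounded,
\begin{equation}\label{eq:renorm}
\int h(\ell)\dv b=\int h'(\ell)(\tr\nabla b-\dv b).
\end{equation}
Take a bounded set $E$ of positive measure on which $\ell$ is bounded. The function $f=\int_0^1P_t1_E\di t$ is positive and Lipschitz, and it vanishes at infinity. For $c>0$, the field $b=(f-c)_+\nabla f$ satisfies $\dv b\ge(f-c)_+(P_11_E-1_E)$. Let $h(t)\uparrow|t|$ with $h\ge0$ and $|h'|\le1$ in \eqref{eq:renorm}. We get $\int|\ell|(f-c)_+P_11_E<\infty$ for all $c>0$, so $\ell\in L^1_{loc}$. The formula follows by letting $h(t)\to t$.
\end{proof}

\subsection{The radial inequality}\label{subsec:radial}

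The next computation is that of the $\mathcal W$-entropy \cite{Ni}, with the dimension $2$ in place of $N$.

\begin{prop}\label{prop:radial}
Let $B$ be a ball, and let $\chi$ be a good cut-off function equal to $1$ on the $1$-neighborhood of $B$. For all $x\in B$ and $s\in(0,1)$,
\begin{equation}\label{eq:radial}
2\int_s^1t\int\chi\, p^x_t\Bigl|\hess\log p^x_t+\frac g{2t}\Bigr|^2\di\m\di t+2\int\chi\,\ell\,p^x_s\le\log\theta(x,\sqrt s)+C .
\end{equation}
\end{prop}

\begin{proof}
Write $p=p_t^x$, $u=\log p$, and
$$I=\int\chi p|\nabla u|^2,\quad S=-\int\chi pu,\quad L=\int\chi\ell p,\quad Q=\int\chi p\Bigl|\hess u+\frac g{2t}\Bigr|^2 .$$
By \eqref{eq:gauss}, we have $tI\le C$ and $S-\log t\le\log\theta(x,\sqrt t)+C$. Moreover, all terms below that contain derivatives of $\chi$ are bounded. In particular $S'=I+O(1)$. Using $\partial_tu=\Delta u+|\nabla u|^2$ and \eqref{eq:bochner} with $\xi=\chi p$, we get
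$$I'\le-2\int\chi p|\hess u|^2-2KI+\int p|\nabla u|^2\Delta\chi .$$
Since $|g|^2=2$, we have $|\hess u|^2=|\hess u+g/2t|^2-t^{-1}\tr\hess u-1/2t^2$. Lemma \ref{lem:density} with $b=\chi\nabla p$ gives
$$\int\chi p\,\tr\hess u=L'-I+O(1).$$
Hence $tI'\le-2tQ+2L'-2I+1/t+C$, which means
$$(tI+S-\log t-2L)'\le-2tQ+C .$$
Integrating over $[s,1]$ gives \eqref{eq:radial}.
\end{proof}

\begin{cor}\label{cor:upper}
On any bounded subset of $X$, we have $\theta(x,r)\le C$ for all $r\le1$.
\end{cor}

\begin{proof}
Let $s\to0$ in \eqref{eq:radial} at a Lebesgue point of $\ell$ where $\rho$ exists. We get $2\ell(x)\le\ell(x)+C$. Thus $\rho$ is essentially bounded on bounded sets.

Suppose that $\theta(x_n,r_n)\to\infty$ with $x_n$ bounded. Then $r_n\to0$. By the measure contraction property, the midpoints of geodesics from $x_n$ to $B_{2r_n}(x_n)\setminus B_{r_n}(x_n)$ form a set of positive measure. Choose such a midpoint $y_n$ with $\rho(y_n)<\infty$, and then $s_n\le r_n$ with
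$$2\theta(y_n,s_n)\ge\sup_{s\le r_n}\theta(y_n,s)\to\infty.$$
A subsequence of $(s_n^{-1}X,y_n)$, with normalized measures, converges to some $(Y,y,\m_Y)$. The point $y$ lies in the interior of a geodesic, and $\m_Y(B_t(y))\le2t^2$ for $t\le1$. A space of rectifiable dimension $1$ has positive density at its interior points \cite{KL}. So $Y$ has rectifiable dimension $2$, and we can pick a $2$-regular point in it.

Let $z_n$ converge to this point, and choose $t_n$ with $t_n/s_n\to0$ sufficiently slowly. Then $(t_n^{-1}X,z_n)\to(\R^2,0)$ and still $\theta(z_n,t_n)\to\infty$. This contradicts Lemma \ref{lem:goodset}, because $\m(E_n)\le C\HH(E_n)$.
\end{proof}

\subsection{The angular inequality}\label{subsec:angular}

The second inequality in \eqref{eq:NPZ} is the Bochner inequality for the \emph{unit} angular field, which is divergence free. To obtain a bounded divergence-free field without symmetry, we minimize an energy of almost linear growth.

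Fix a smooth, concave, nondecreasing function $a_0\colon[0,\infty)\to[0,3]$ with $a_0(t)=t$ on $[0,2]$. For $\epsilon\in(0,1)$, let $a(t)=\epsilon t+(1-\epsilon)a_0(t)$, so that $0<a'\le a/t\le1$. Let $\Phi$ and $\Phi_0$ be the primitives of $a$ and $a_0$ that vanish at $0$. A vector field $\omega$ on an open set $A$ is \emph{$\epsilon$-minimizing} if locally $\omega=\nabla u$, where $u\in W^{1,2}$ minimizes $\int\Phi(|\nabla u|)$ among its compactly supported perturbations.

The following estimate is modeled on the integral gradient estimates for minimal graphs. Second-order regularity for quasilinear equations on $\RCD$ spaces is studied in \cite{BV,SV}; we include a short proof of the case we need.

\begin{lem}\label{lem:cacc}
Let $\omega$ be $\epsilon$-minimizing on $A$, and let $w=|\omega|$. Let $1\le\lambda<2$, $0<\beta\le\gamma:=1/N$, and $v=(\min\{w,2\}-\lambda)_+^{3/2}$. Then $v\in W^{1,2}_{loc}(A)$, and for all $\eta\in\Lip_c(A)$,
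$$\int\eta^2|\nabla v|^2\le C(K,N)\int_{\{w>\lambda\}}(1+\epsilon w)\bigl(\min\{w^\beta/\beta,\,w^\gamma\}|\nabla\eta|^2+w^\gamma\eta^2\bigr).$$
\end{lem}

\begin{proof}
\textbf{Step 1.} A local primitive $u$ of $\omega$ is locally in $D(\Delta)$.

Let $\chi$ be a good cut-off function supported in the domain of $u$. Extend $u$ from a neighborhood of this support to a function in $W^{1,2}(X)$, and let $u_t=P_tu$. We compare $u$ with $u+\chi^2(u_t-u)$. Minimality, convexity and $a(t)\le t$ give
$$0\le\int\chi^2\bigl(\Phi(|\nabla u_t|)-\Phi(|\nabla u|)\bigr)+C\|\chi(u_t-u)\|_2 .$$
By Jensen's inequality, $\Phi_0(|\nabla u_t|)\le e^{2|K|t}P_t\Phi_0(|\nabla u|)$. Since $\Delta\chi^2$ is bounded, the part of the integral involving $\Phi_0$ is at most $Ct$. Differentiating the quadratic part in time, we find
$$0\le\int_0^t\bigl(-\epsilon\|\chi\Delta u_s\|_2^2+C\|\chi\Delta u_s\|_2+C\bigr)\di s .$$
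Thus $\|\chi\Delta u_s\|_2$ is bounded along a sequence $s\to0$, which proves Step 1.

\textbf{Step 2.} Write $H=\hess u$. Let $k\ge0$ be a $C^1$ function that vanishes near $0$, with $k(t)$ and $tk'(t)$ bounded. For $\xi=\eta^2k(w)$,
\begin{equation}\label{eq:bochner2}
\int\xi\bigl((\Delta u)^2-|H|^2-Kw^2\bigr)+\ip{\nabla\xi}{(\Delta u)\,\omega-H\omega}\ge0 .
\end{equation}
For test functions, this follows from \eqref{eq:bochner} by an integration by parts, with any nonnegative weight in $\Lip_c$ in place of $\eta^2$. The integrand is quadratic in $(H,\Delta u,\nabla u)$, with bounded coefficients that are continuous in $\nabla u$. So the inequality extends to $D(\Delta)$, and then to $\omega$ by a partition of unity.

\textbf{Step 3.} Define $\zeta(t)=0$ for $t\le\lambda$, and
$$\zeta(t)=\bigl(t^{-\beta}+t^{-\gamma}+(t-\lambda)^{-2}\bigr)^{-1}\quad\text{for }t>\lambda .$$
By differentiating $1/\zeta$, we see that for $t>\lambda$,
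\begin{equation}\label{eq:zeta}
\zeta\le t^\gamma,\qquad \frac{\zeta^2}{t\zeta'}\le\min\Bigl\{\frac{t^\beta}\beta,\frac{t^\gamma}\gamma\Bigr\},\qquad \zeta'\ge\tfrac29(t-\lambda)\ \text{ if }t\le2 .
\end{equation}
We take $k=a\zeta/t^2$. On $\{w>0\}$, write $e=\omega/w$, $\nabla w=He=\mu e+\tau$ with $\tau\perp e$, and $\Delta u=\mu+\nu$. Then $|H|^2\ge\mu^2+2|\tau|^2$, so the integrand in \eqref{eq:bochner2} is at most
$$\eta^2\Bigl(k\nu^2+\frac{(a\zeta)'}w(\mu\nu-|\tau|^2)-Ka\zeta\Bigr)+2\eta\zeta\frac aw\ip{\nabla\eta}{\nu e-\tau}.$$
The Euler--Lagrange equation $\dv(ae)=0$ reads $a'\mu+a\nu/w=0$. It implies $k\nu^2+(a\zeta)'\mu\nu/w=-a'\zeta'\mu^2$. With $Q=a'\mu^2+(a/w)|\tau|^2$, it also gives $(a/w)^2|\nu e-\tau|^2\le(a/w)Q$. By the Cauchy--Schwarz inequality,
$$\int\eta^2\zeta'Q\le4\int_{\{w>\lambda\}}a\,\frac{\zeta^2}{w\zeta'}|\nabla\eta|^2+2|K|\int\eta^2a\zeta .$$
On $\{\lambda<w<2\}$ we have $Q=|\nabla w|^2$. The lemma now follows from \eqref{eq:zeta} and $a\le3+\epsilon w$.
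\end{proof}

\begin{lem}\label{lem:loops}
Every $x\in X^\circ$ has, arbitrarily close to it, arbitrarily short closed geodesic polygons with nonzero winding number around $x$.
\end{lem}

\begin{proof}
For small $s$, plane topology provides a loop with nonzero winding number in $B_{2s}(x)\setminus\overline B_s(x)$. Approximate it by an inscribed polygon with edges shorter than $s/100$. Move each vertex to a nearest point of an $s/100$-net of the annulus with at most $C(K,N)$ points. The two polygons differ by quadrilaterals of length at most $s/10$, which avoid $x$. Either one of these has nonzero winding number, or the new polygon does. In the second case, so does one of its closed subpolygons without repeated vertices. This has length at most $C(K,N)s$.
\end{proof}

\begin{prop}\label{prop:lower}
For every $x_0\in X^\circ$ there is $c>0$ such that $\limsup_{r\to0}\theta(x,r)\ge c$ for all $x$ in a neighborhood of $x_0$.
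\end{prop}

\begin{proof}
We argue by contradiction. Then there are $x_n\to x_0$ and $T_n\to\infty$ such that $\theta(x_n,r)\le1/n$ for all $r\le e^{-T_n}$. Let $\eta_n$ be equal to $0$ on $B_{e^{-2T_n}}(x_n)$, equal to $1$ outside $B_{e^{-T_n}}(x_n)$, and affine in $\log d(x_n,\cdot)$ in between. Then
\begin{equation}\label{eq:eta}
|\nabla\eta_n|\le e^{2T_n},\qquad \int|\nabla\eta_n|^2\le\frac C{nT_n}.
\end{equation}
Fix a closed topological disc $\mathcal D\subset X^\circ$ containing a ball $B_{2R}(x_0)$. Let $A_n=B_R(x_0)\setminus\overline B_{e^{-3T_n}}(x_n)$.

\textbf{Step 1.} We construct the winding fields.

Let $c_n$ be a shortest geodesic from $x_n$ to $\partial\mathcal D$. By the Schoenflies theorem, we may identify $(\mathcal D,c_n)$ with the unit disc and its radius $[0,1]$. Define $\vartheta_n\colon A_n\to\R/\Z$ as $\min\{d(\cdot,c_n)/s,1\}$ on the first quadrant and as $0$ elsewhere. If $s=s_n$ is small enough, then $\vartheta_n$ is locally Lipschitz, and its degree on a loop is the winding number around $x_n$. By Corollary \ref{cor:upper},
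$$\int_{A_n}|\nabla\vartheta_n|\le s^{-1}\m(B_s(c_n))\le C .$$
Let $\delta\in(0,1)$, to be fixed later. Let $\omega_n$ minimize $\int_{A_n}\Phi(|\omega|)$ over the $L^2$-closure of $\{\delta\nabla\vartheta_n+\nabla f:f\in\Lip(X)\}$. By the Poincar\'e inequality, $\omega_n$ is locally a gradient, so it is $\epsilon$-minimizing. Put $w_n=|\omega_n|$. For all sufficiently small $\epsilon$, comparison with $\delta\nabla\vartheta_n$ gives
\begin{equation}\label{eq:energy}
\int_{\{w_n>1\}}w_n+\epsilon\int_{A_n}w_n^2\le C\delta .
\end{equation}
By H\"older's inequality, $\epsilon\int_{\{w_n>1\}}w_n^{1+\gamma}\le C\epsilon^{1-\gamma}$. We choose $\epsilon=\epsilon_n$ so small that \eqref{eq:energy} holds and $\epsilon_n^{1-\gamma}e^{4T_n}\to0$.

\textbf{Step 2.} For small $\delta$, the functions $v_n=(\min\{w_n,2\}-3/2)_+^{3/2}$ tend to $0$ in $W^{1,2}_{loc}(B_{R/4}(x_0)\setminus\{x_0\})$.

Let $M(\lambda,r)=\limsup_n\m(\{w_n>\lambda\}\cap B_r(x_0))$. Fix $1\le\lambda<\lambda'\le2$ and $R/4\le r'<r\le R$. Let $\chi\in\Lip_c(B_r(x_0))$ take values in $[0,1]$, with $\chi=1$ on $B_{r'}(x_0)$ and $|\nabla\chi|\le2/(r-r')$. We apply Lemma \ref{lem:cacc} with $\eta=\chi\eta_n$ and $\beta=1/T_n$. The terms containing $\epsilon_n$ tend to $0$. So does the term containing $\nabla\eta_n$, because \eqref{eq:eta} and \eqref{eq:energy} give
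$$\frac1\beta\int_{\{w_n>1\}}w_n^\beta|\nabla\eta_n|^2\le CT_n\|\nabla\eta_n\|_\infty^{2\beta}\Bigl(\frac C{nT_n}\Bigr)^{1-\beta}\le\frac C{\sqrt n}.$$
Let $v_{n,\lambda}$ be the function in Lemma \ref{lem:cacc}. Estimating the other terms by H\"older's inequality, we obtain
\begin{equation}\label{eq:degiorgi}
\limsup_n\int|\nabla(\chi\eta_nv_{n,\lambda})|^2\le\frac C{(r-r')^2}M(\lambda,r)^{1-\gamma},
\end{equation}
with $C$ independent of $\delta$. The Sobolev inequality with exponent $2N/(N-2)$ now yields
$$M(\lambda',r')\le\Bigl(\frac C{(\lambda'-\lambda)^3(r-r')^2}\Bigr)^{\frac N{N-2}}M(\lambda,r)^{\frac{N-1}{N-2}} .$$
Since $M(1,R)\le C\delta$, De Giorgi's iteration gives $M(3/2,R/2)=0$ when $\delta$ is small. We fix such a $\delta$. Step 2 then follows from \eqref{eq:degiorgi}.

\textbf{Step 3.} By Lemma \ref{lem:loops}, there is a polygon in $B_{R/4}(x_0)\setminus\{x_0\}$ of length less than $\delta/4$ with nonzero winding number. Subdivide it finely, and move its vertices independently and uniformly within tiny balls. This gives a probability measure on loops $c$ of length less than $\delta/2$. These loops lie in a compact subset of $B_{R/4}(x_0)\setminus\{x_0\}$, and they wind around $x_n$ for large $n$. By the measure contraction property, each edge is distributed as a test plan.

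We have $\int_c|\delta\nabla\vartheta_n+\nabla f|\ge\delta$ for a.e.\ $c$, and in the limit $\int_cw_n\ge\delta$ for a.e.\ $c$. So $w_n>2$, and thus $v_n=2^{-3/2}$, on a part of $c$ of positive length. Therefore
$$2^{-3/2}\le\frac1{\mathrm{length}(c)}\int_cv_n+\int_c|\nabla v_n| .$$
Averaging over $c$ contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ahlfors}]
The upper bound is Corollary \ref{cor:upper}. By Proposition \ref{prop:lower}, $\ell$ is bounded below near $E$. Since $\ell\in L^1_{loc}$, \eqref{eq:gauss} gives $\int\chi\ell p_s^x\ge-C$ for $x\in E$. The lower bound then follows from \eqref{eq:radial}.
\end{proof}

In particular, $\m$ and $\HH$ are locally comparable on $X^\circ$. Returning to \eqref{eq:radial}, we also see that for every $x\in X^\circ$,
\begin{equation}\label{eq:defect}
\int_0^1t\int\chi\,p^x_t\Bigl|\hess\log p^x_t+\frac g{2t}\Bigr|^2\di\m\di t<\infty .
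\end{equation}

\section{Recovering a conformal metric and its curvature}\label{sec:conformal}

\subsection{Statements and an outline}

\noindent\textbf{Goal:} We construct the charts of Theorem \ref{main:conformal}. We call a point of a chart \emph{good} if, in a neighborhood of it, $\ell\in W^{1,2}$ and \eqref{eq:main} holds.

\begin{thm}\label{thm:good}
Every point is good.
\end{thm}

\noindent\textbf{Step 1: Coordinates.} Theorem \ref{thm:ahlfors} allows us to uniformize $X^\circ$ locally (Section \ref{subsec:chart}).

\noindent\textbf{Step 2: Reduction to almost Euclidean balls.} In Section \ref{subsec:reduction}, we show that isolated points are removable and that tangent cones are regular away from their base points.

\noindent\textbf{Step 3: A Gauss--Bonnet inequality.} In Section \ref{subsec:trace}, we trace the Bochner inequality in a harmonic frame, on the set where the frame is nondegenerate. The Hessian terms combine into the Jacobian of a map to the hyperbolic plane.

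\noindent\textbf{Step 4: Removing the degenerate set.} On an almost Euclidean ball, the integral of this Jacobian is quadratically small, as in Wente's inequality \cite{Wente}. In Section \ref{subsec:small}, we use this to reach the degenerate set one level at a time.

\subsection{Isothermal coordinates}\label{subsec:chart}

\begin{prop}\label{prop:chart}
Every point of $X^\circ$ has a neighborhood with a quasisymmetric homeomorphism $z$ onto a planar disc such that:\\
(1) a bounded function $f$ is locally $W^{1,2}$ on $X$ if and only if it is so in the plane, and then $|\nabla f|=e^{-\phi}|Df|$;\\
(2) $\HH=e^{2\phi}\di A$, and $e^{2\phi}$ is an $A_\infty$ weight.
\end{prop}

\begin{proof}
By Rajala's theorem \cite[Theorems 1.4 and 1.6]{Rajala}, a metric space homeomorphic to $\R^2$ with $\HH(B_r)\le Cr^2$ has a homeomorphism $z$ onto a planar domain that preserves the conformal modulus up to a constant factor. We apply this to a small open disc in $X^\circ$. By \cite{Williams}, $z$ and $z^{-1}$ are then analytically quasiconformal. So they preserve bounded Sobolev functions, and for Borel sets $E$,
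$$C^{-1}\int_{z(E)}|Df|^2\di A\le\int_E|\nabla f|^2\di\HH\le C\int_{z(E)}|Df|^2\di A .$$
Taking for $f$ a distance function or a linear function of $z$, we see that null sets correspond, and that the Gram matrix $G_z$ of $z$ is positive definite with bounded eccentricity. The chain rule $|\nabla f|^2=G_z(Df,Df)$ extends by density from smooth functions of $z$ to Sobolev functions. By the measurable Riemann mapping theorem, we can compose $z$ with a planar quasiconformal map so that $G_z=e^{-2\phi}I$. This gives (1).

The map $z$ is Lipschitz on countably many sets that cover almost everything, so the area formula gives $\di A=e^{-2\phi}\HH$. Since $X^\circ$ is locally Ahlfors $2$-regular and supports a Poincar\'e inequality, $z$ is locally quasisymmetric \cite[Theorem 9.8]{HKST}. We shrink the chart accordingly. On a planar disc $B$ of radius $r$, apply the Euclidean Poincar\'e inequality to the $d$-distance from the center. By quasisymmetry,
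$$\HH(B)^{1/2}\le C\operatorname{diam}_dB\le\frac Cr\int_Be^\phi\di A .$$
This is a reverse H\"older inequality, and Gehring's lemma gives (2).
\end{proof}

We set $\psi=\phi+\ell/2$, so that $\m=e^{2\psi}\di A$. Proposition \ref{prop:chart} has the following consequences.\\
$\bullet$ Harmonic functions on $X$ are the solutions of the planar equation $\dv(\rho Du)=0$.\\
$\bullet$ The functions $\phi$ and $\psi$ lie in BMO, and $e^{2\phi}\in L^p$ for some $p>1$. Thus the logarithmic potential of $e^{2\phi}\di A$ is continuous.\\
$\bullet$ Suppose that $x_n\to x\in X^\circ$, $r_n\to0$ and $(r_n^{-1}X,x_n)\to(Y,y)$. After composition with similarities of $\C$, the charts subconverge to a homeomorphism $(Y,y)\to(\C,0)$, by the compactness of quasisymmetric maps.

\subsection{Reduction to almost Euclidean balls}\label{subsec:reduction}

We recall the method of Bers and Vekua; see \cite{BBC} for coefficients in $L^2$. Suppose that $\ell\in W^{1,2}$ on a disc. Then $u$ is harmonic if and only if $F=\rho^{1/2}\partial u$ solves
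\begin{equation}\label{eq:vekua}
\bar\partial F=-\tfrac12(\partial\ell)\bar F,
\end{equation}
and every $L^2$ solution $F$ arises in this way. The Cauchy transform $\mathcal C$ inverts $\bar\partial$ and maps $L^2$ to $W^{1,2}$. Given a solution $F$, let $s=-\frac12\mathcal C((\partial\ell)\bar F/F)$. Since $F\in L^p_{loc}$ for some $p>2$ by Meyers' estimate, the product rule shows that $e^{-s}F$ is holomorphic. So if $F\not\equiv0$, then $F$ locally has a logarithm in $W^{1,2}$ outside a discrete set. Conversely, Schauder's theorem gives a fixed point of $s\mapsto-\frac12\mathcal C(e^{\bar s-s}\partial\ell)$, and $F=e^s$ solves \eqref{eq:vekua}. So there is a harmonic $u$ with $\log|Du|\in W^{1,2}$ on the whole disc.

\begin{lem}\label{lem:isolated}
If all points in a punctured neighborhood of $x$ are good, then $x$ is good.
\end{lem}

\begin{proof}
Let $z(x)=0$. Let $\psi_1$ be the sum of $\psi$ and a continuous solution $P$ of $\Delta_0P=Ke^{2\phi}$. On a punctured disc, $\psi_1$ is superharmonic, and its Riesz measure satisfies $\mu\ge\frac1{2(N-2)}|D\ell|^2\di A$. The mean $M(t)$ of $\psi_1$ over $\{|z|=e^{-t}\}$ is concave. Since $\psi\in\mathrm{BMO}$, we have $\int_t^{t+1}|M|\le Ct$ for large $t$. Hence $M'$ is bounded below, which means that $\mu$ is finite near $0$. As $\ell$ is bounded, it belongs to $W^{1,2}$ across $0$.

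The difference between $\psi_1$ and the potential of $\mu$ is harmonic on a punctured disc and lies in $L^2$. Therefore $-\Delta_0\psi_1=\mu+2\pi c\,\delta_0$, where $M(t)=ct+o(t)$. Take a harmonic $u$ near $0$ with $\log|Du|\in W^{1,2}$. It is locally Lipschitz on $X$, so $\psi_1\ge\log|Du|-C$ near $0$. The circular means of a $W^{1,2}$ function are $o(t)$. Thus $c\ge0$, and \eqref{eq:main} holds across $0$.
\end{proof}

\begin{lem}\label{lem:tangent}
Let $(Y,o)$ be a tangent cone at $x\in X^\circ$. Then every tangent cone of $Y$ at a point $y\ne o$ is $\R^2$.
\end{lem}

\begin{proof}
Let $(r_n^{-1}X,x)\to(Y,o)$, and fix $t_0>0$. The integral in \eqref{eq:defect} is scale invariant. So there are $t_n\to t\in[t_0,2t_0]$ such that, on $r_n^{-1}X$, the functions $f_n=-2t_n\log p^x_{t_n}$ satisfy $|\hess f_n-g|\to0$ in $L^2_{loc}$. We have
$$\nabla(|\nabla f_n|^2-2f_n)=2(\hess f_n-g)\nabla f_n.$$
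Hence the limit $f=-2t\log p_t^o$ satisfies $|\nabla f|^2=2f+c$ for a constant $c$. If $t_0$ is small, then $f(y)>f(o)$ by \eqref{eq:gauss}, and so $2f(y)+c>0$. As $\Delta f$ is locally bounded, any blow-up of $f$ at $y$ is harmonic, with a gradient of constant nonzero length.

It follows that every tangent cone at $y$ splits as $\R\times Z$, where $Z$ has rectifiable dimension at most $1$. This cone is also a limit of rescalings of $X$ at points tending to $x$, so it is homeomorphic to $\C$. By \cite{KL}, $Z$ is a line.
\end{proof}

\subsection{From RCD to a Gauss--Bonnet inequality}\label{subsec:trace}

Let $U=(u_1,u_2)$ be harmonic and Lipschitz on an open subset of a chart, with $\det DU\ge0$ a.e. Let $G$ be its Gram matrix, $J=\sqrt{\det G}$, and $j=\log J$. On $\{J>0\}$, we define a map $h$ to the hyperbolic upper halfplane, together with its energy density, a $1$-form and its Jacobian:
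$$h=h_1+ih_2=\frac{G_{12}+iJ}{G_{11}},\qquad \mathbf e^2=\frac{|Dh_1|^2+|Dh_2|^2}{h_2^2},\qquad \beta=\frac{\di h_1}{h_2},\qquad \JJ\di A=\frac{\di h_1\wedge\di h_2}{h_2^2}.$$
The entries of $G$ are bounded and locally $W^{1,2}$. On each set $\{j>-T\}$, both $j$ and $h$ are Lipschitz functions of $G$, and $h_2$ is bounded below. If we compose $U$ with a linear map of positive determinant, then $j$ changes by a constant and $h$ by an orientation-preserving isometry. So $Dj$, $\mathbf e$ and $\JJ$ are unchanged.

\begin{lem}\label{lem:trace}
Let $\xi=\chi\,\zeta(j)$, where $\chi\ge0$ is smooth with compact support, and $\zeta\ge0$ is Lipschitz and vanishes near $-\infty$. Then $\xi\ell\in W^{1,2}$, so that $D\ell$ is defined a.e.\ on $\{J>0\}$. Moreover,
\begin{gather}
\mathbf e^2=|D\ell|^2-2\JJ,\qquad \int\xi\JJ\di A=-\int\di\xi\wedge\beta,\label{eq:null}\\
-\int D\xi\cdot Dj\di A\ge\int\xi\Bigl(\frac{|D\ell|^2}{N-2}+\JJ+2Ke^{2\phi}\Bigr)\di A.\label{eq:trace}
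\end{gather}
\end{lem}

\begin{proof}
Define a vector field $B$ on $\{J>0\}$ by $\ip B{\nabla u_i}=-\tr\hess u_i$. By Lemma \ref{lem:density} and approximation,
\begin{equation}\label{eq:B}
\int\ell\ip{\nabla\eta}{\nabla u_i}=-\int\eta\ip B{\nabla u_i}
\end{equation}
for compactly supported $\eta\in W^{1,2}$ that vanish on $\{J=0\}$. For a test function $f$, we can write $\xi\nabla f=\sum\eta_i\nabla u_i$, where $\eta_i=\xi\sum_kG^{ik}\ip{\nabla f}{\nabla u_k}\in W^{1,2}$. Then \eqref{eq:B} gives $\int\xi\ell\,\Delta f=-\int\ip{\xi B+\ell\nabla\xi}{\nabla f}$. Taking $f=P_{2t}(\xi\ell)$, we see that $\|\nabla P_t(\xi\ell)\|_2$ stays bounded as $t\to0$. Thus $\xi\ell\in W^{1,2}$, and \eqref{eq:B} shows that $\nabla\ell=B$.

Applied to all linear combinations of $u_1$ and $u_2$, \eqref{eq:bochner} is an inequality between matrix-valued measures. It can be tested against any nonnegative definite matrix with bounded, compactly supported $W^{1,2}$ entries, as one sees by regularizing with the heat flow. We use the matrix $\xi\rho^{-1}G^{-1}$ and obtain
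$$-\int\ip{\nabla\xi}{\nabla j}\di\HH\ge\int\xi\Bigl(\frac{|\nabla\ell|^2}{N-2}+2K+Z\Bigr)\di\HH,$$
where
$$Z=\sum G^{ik}\ip{\hess u_i}{\hess u_k}-\tfrac12\bigl|G^{-1/2}(\nabla G)G^{-1/2}\bigr|^2-\ip{\nabla\ell}{\nabla j}.$$
The quantity $Z$ is invariant under linear changes of $U$, so we may compute it at a point where $G=I$. In the positive orthonormal frame $\nabla u_1,\nabla u_2$, write
$$\hess u_1=\begin{pmatrix}a&b\\b&a'\end{pmatrix},\qquad \hess u_2=\begin{pmatrix}c&b'\\b'&c'\end{pmatrix}.$$
Then
\begin{align*}
\nabla\ell&=-(a+a',\,c+c'), & \nabla j&=(a+b',\,b+c'),\\
\nabla h_1&=(b+c,\,a'+b'), & \nabla h_2&=(b'-a,\,c'-b).
\end{align*}
Expanding, we find
$$Z=aa'+cc'+ab'+bc'-a'b'-bc-b^2-b'^2=\det(\nabla h_1,\nabla h_2)$$
and $|\nabla h_1|^2+|\nabla h_2|^2+2Z=|\nabla\ell|^2$. This proves \eqref{eq:trace} and the first identity in \eqref{eq:null}. The second identity is $\int\di(\xi/h_2)\wedge\di h_1=0$.
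\end{proof}

\subsection{Removing the degenerate set}\label{subsec:small}

\begin{prop}\label{prop:flat}
Suppose that $x_n\to x\in X^\circ$, $r_n\to0$, and $(r_n^{-1}X,x_n)\to(\R^2,0)$. Then $x_n$ is good for infinitely many $n$.
\end{prop}

\begin{proof}
We replace $(d,\m,K)$ by $(d/r_n,\m/r_n^2,r_n^2K)$, which changes neither $\rho$ nor \eqref{eq:main}. We center the charts at $x_n$ and normalize them so that a subsequence converges to a homeomorphism $z_\infty\colon\R^2\to\C$. Let $U_n$ be the maps in \eqref{eq:split}.

\textbf{Step 1.} For a subsequence, $U_n$ is injective on a fixed disc around $0$.

The argument is adapted from \cite{AN}. Define the conjugate map $V_n$ by $\di V_n=\rho*\di U_n$ and $V_n(0)=0$. For unit vectors $v\in\R^2$, the maps $f_{n,v}=v\cdot U_n+i\,v\cdot V_n$ are quasiregular, with bounded distortion and bounded energy. They subconverge, locally uniformly and uniformly in $v$, to quasiregular maps $f_v$ with real part $v\cdot z_\infty^{-1}$. The level sets of this real part are arcs, so $f_v$ has no branch points. By a degree argument and compactness in $v$, all $f_{n,v}$ with $n$ large are injective on a fixed disc. If $U_n(p)=U_n(q)$ in this disc, choose $v\perp V_n(p)-V_n(q)$. Then $f_{n,v}(p)=f_{n,v}(q)$, and so $p=q$.

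After a reflection in the target, we thus have $\det DU_n\ge0$ a.e. We rescale the charts so that the fixed disc is $\{|z|<2\}$. By \eqref{eq:split} and the $A_\infty$ property, $G\to I$ in the planar $W^{1,2}$ norm. Given $\delta>0$, we can therefore fix a large $n$ and a disc $\Disc$ of generic radius in $(1,2)$ such that
$$\int_\Disc|DG|^2\di A+\int_{\partial\Disc}|DG|+\sup_{\partial\Disc}|G-I|+|K|\le\delta .$$
Line integrals are taken with respect to Euclidean length. The constants below do not depend on $n$ or $\delta$.

\textbf{Step 2.} We describe the level sets of $j$.

For a.e.\ $s<-1$, the set $\Disc\cap\{j<s\}$ has finite perimeter. By \cite[Corollary 1]{ACMM}, its oriented essential boundary $\Gamma_s$ is a countable sum of rectifiable Jordan curves whose lengths add up to the perimeter. Moreover, the set is covered, up to a null set, by the pairwise disjoint interiors of some of these curves. Put
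$$\Omega_s=\Disc\cap\{j>s\},\qquad \Lambda(s)=\int_{\Gamma_s}(|Dj|+\mathbf e).$$
By the coarea formula, for a.e.\ $s$, a sequence of mollifications of $G$, $DG$ and $\rho DG$ converges in $L^1(\Gamma_s)$. In particular, $G$ is absolutely continuous on each curve, its mollifications converge uniformly there, and $j=s$ there. From now on we use only such levels, and discard further null sets of levels when we differentiate in $s$.

\textbf{Step 3.} If $\Lambda(s)\le1$, then
\begin{equation}\label{eq:up}
\int_{\Gamma_s}|Dj|+\int_{\Omega_s}(\mathbf e^2+|D\ell|^2)\di A\le C(\delta+\Lambda(s)^2).
\end{equation}

In Lemma \ref{lem:trace}, let $\chi\to1_\Disc$ and then $\zeta\to1_{(s,\infty)}$. We get
$$\int_{\Gamma_s}|Dj|+\int_{\Omega_s}\Bigl(\frac{|D\ell|^2}{N-2}+\JJ\Bigr)\di A\le C\delta,\qquad \Bigl|\int_{\Omega_s}\JJ\di A\Bigr|\le C\delta+\sum_\Gamma\Bigl|\int_\Gamma\beta\Bigr|,$$
where the sum is over the Jordan curves in $\Gamma_s$. Let $L\le1$ be the hyperbolic length of $h|_\Gamma$, and let $p\in\Gamma$. Since $\Gamma$ is closed,
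$$\Bigl|\int_\Gamma\beta\Bigr|=\Bigl|\int_\Gamma\Bigl(1-\frac{h_2}{h_2(p)}\Bigr)\frac{\di h_1}{h_2}\Bigr|\le(e^L-1)L\le2L^2 .$$
So the sum is at most $2\Lambda(s)^2$. Together with \eqref{eq:null}, this gives \eqref{eq:up}.

\textbf{Step 4.} If $\Lambda(s)\le1$, then
\begin{equation}\label{eq:down}
\int_{\Disc\cap\{s-2<j<s\}}(|Dj|^2+\mathbf e^2)\di A\le C(\delta+\Lambda(s)).
\end{equation}

Let $V$ be one of the disjoint Jordan domains covering $\Disc\cap\{j<s\}$, and let $\Gamma=\partial V$. Compose $U_n$ with a linear map to get a map $\tilde U$ whose Gram matrix $\tilde G$ equals $I$ at some point of $\Gamma$. Along $\Gamma$, we have $\det\tilde G=1$, and $h$ moves by a hyperbolic distance of at most $1$. Hence
$$\tr\tilde G\le2\cosh1<4,\qquad |D\tr\tilde G|\le C(|Dj|+\mathbf e)\qquad\text{on }\Gamma .$$
By \eqref{eq:bochner},
$$\dv(\rho D\tr\tilde G)\ge2\bigl(|\hess\tilde U|^2-\delta\tr\tilde G\bigr)e^{2\psi}.$$
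For small $\delta$, the first Dirichlet eigenvalue of $\Disc$ is much larger than $\delta$, so the maximum principle gives $\tr\tilde G\le8$ on $V$. Mollifying the last inequality and applying the divergence theorem on $V$, we obtain
$$\int_V|\hess\tilde U|^2\di\m\le C\int_\Gamma(|Dj|+\mathbf e)+C\delta\,\m(V).$$
On $V\cap\{j>s-2\}$, we have $\tr\tilde G\le8$ and $\det\tilde G\ge e^{-4}$. It follows that $|Dj|^2+\mathbf e^2\le C|\hess\tilde U|^2e^{2\psi}$ there. Summing over $V$ proves \eqref{eq:down}.

\textbf{Step 5.} We iterate these two estimates.

Let $\eta>0$ be small and $\delta\le\eta^2$. By the coarea formula and the choice of $\Disc$, some $s\in(-2,-1)$ has $\Lambda(s)\le C\delta\le\eta$. Suppose now that $\Lambda(s)\le\eta$. By \eqref{eq:down} and the coarea formula, $\int_{s-2}^s\Lambda\le C\eta$. Thus the set $E=\{t\in(s-2,s-1):\Lambda(t)\le4C\eta\}$ has measure at least $1/2$. Applying \eqref{eq:up} at the levels in $E$, we get
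$$\int_{j^{-1}(E)}|Dj|^2\di A=\int_E\int_{\Gamma_t}|Dj|\di t\le C'\eta^2,\qquad \int_{j^{-1}(E)}\mathbf e^2\di A\le C'\eta^2 .$$
Hence $\int_E\Lambda\le2C'\eta^2$. If $\eta$ is small enough, some $t\in(s-2,s-1)$ therefore has $\Lambda(t)\le\eta$. This produces levels tending to $-\infty$, with gaps less than $2$, at which \eqref{eq:up} and \eqref{eq:down} apply. Consequently, for all $T\ge1$,
\begin{equation}\label{eq:finite}
\int_{\Disc\cap\{J>0\}}(\mathbf e^2+|D\ell|^2)\di A\le C,\qquad \int_{\Omega_{-T}}|Dj|^2\di A\le CT .
\end{equation}

\textbf{Step 6.} We derive \eqref{eq:main}.

Let $\zeta_T=(1+\min\{j,0\}/T)_+$. By \eqref{eq:finite}, $\int_\Disc|D\zeta_T|^2\di A\le C/T$. So the limit $1_{\{J>0\}}$ of $\zeta_T$ is constant, and $\zeta_T\to1$ in $W^{1,2}(\Disc)$. Multiplying $\ell$ and the truncations of $\log h_2$ by $\zeta_T$, we find that $\ell,\log h_2\in W^{1,2}(\Disc)$. Also $(1+j_-)^{1/3}\in W^{1,2}(\Disc)$ by \eqref{eq:finite}, so $j\in W^{1,1}(\Disc)$. We take $\xi=\chi\zeta_T$ in Lemma \ref{lem:trace} and let $T\to\infty$. Since $D\zeta_T\cdot Dj\ge0$, we obtain
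\begin{equation}\label{eq:j}
\di\beta=\JJ\di A,\qquad \Delta_0j\ge\frac{|D\ell|^2}{N-2}+\JJ+2Ke^{2\phi}
\end{equation}
as distributions on $\Disc$.

The functions $F_i=\rho^{1/2}\partial u_i$ solve \eqref{eq:vekua}, and $F_2/F_1=\bar h$. Outside a discrete set, $\log F_1$ is locally $W^{1,2}$, and \eqref{eq:vekua} gives $\bar\partial\bar h=2ih_2\,\bar\partial\log F_1$ a.e. For $\kappa=2\log|F_1|+\log h_2$, this identity says that
$$*\di\kappa=2\di\arg F_1+\beta .$$
Hence $\Delta_0\kappa=\JJ$. On the other hand, $J=h_2G_{11}=4e^{\kappa-2\psi}$. Subtracting $\Delta_0\kappa$ from the inequality in \eqref{eq:j} proves \eqref{eq:main} outside a discrete set. By Lemma \ref{lem:isolated}, every point of $\Disc$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:good}]
Suppose that $x$ is not good. By Lemma \ref{lem:isolated}, there are points $x_n\to x$, different from $x$, that are not good. After passing to a subsequence, the spaces $(d(x,x_n)^{-1}X,x)$ converge to a tangent cone $(Y,o)$, and $x_n\to y\neq o$. By Lemma \ref{lem:tangent} and a diagonal argument, there are $r_n\to0$ with $(r_n^{-1}X,x_n)\to(\R^2,0)$. This contradicts Proposition \ref{prop:flat}.
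\end{proof}

\section{Metric structure of the interior}\label{sec:proof}

We fix $x\in X^\circ$ and a chart centered at $x$. By Theorem \ref{thm:good}, near $0$ the function $\psi$ is the sum of a superharmonic function and a continuous one. Let $2\pi\kappa\ge0$ be the mass of $-\Delta_0\psi$ at $0$. Since $\psi\ge-\kappa\log|z|-C$ and $e^{2\psi}$ is integrable, we have $\kappa<1$. Hence, on a small disc,
\begin{equation}\label{eq:potential}
\psi=\psi_0+\text{a continuous function},\qquad \psi_0(z)=-\frac1{2\pi}\int\log|z-z'|\di\mu(z'),
\end{equation}
where $\mu\ge0$ has compact support and total mass less than $2\pi$.

\begin{prop}\label{prop:cone}
The tangent cone at $x$ is the flat cone of angle $2\pi(1-\kappa)$, equipped with a multiple of $\HH$.
\end{prop}

\begin{proof}
Let $\bar\phi_r$ be the mean of $\phi$ on $\{|z|<r\}$, and let $\lambda_r=re^{\bar\phi_r}$. By Proposition \ref{prop:chart}, $\lambda_r$ is comparable to the $d$-diameter of this disc. Since $\lambda_r$ is continuous in $r$, every tangent cone has the form $(\C,d_\infty)$, where $d_\infty$ is a locally uniform limit of the metrics $d_r(z,z')=d(rz,rz')/\lambda_r$ along a sequence $r\to0$.

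The conformal factor of $d_r$ is $e^{\phi_r}$, where $\phi_r(z)=\phi(rz)-\bar\phi_r$. Since $\ell\in W^{1,2}$, its mean oscillation on small discs tends to $0$. Together with \eqref{eq:potential}, this shows that $e^{\phi_r}\to c|z|^{-\kappa}$ locally in measure, for a constant $c>0$. By the $A_\infty$ property, the convergence holds in $L^2_{loc}$. The normalized measures thus converge to a multiple of $|z|^{-2\kappa}\di A$.

Let $d_\kappa$ be the cone metric $c|z|^{-\kappa}|\mathrm dz|$. A distance function $f$ of $d_\infty$ satisfies $|Df|\le c|z|^{-\kappa}$ a.e., so $d_\infty\le d_\kappa$. Conversely, a distance function $f$ of $d_\kappa$ satisfies $(|Df|-e^{\phi_r})_+\to0$ in $L^2_{loc}$. By the lower semicontinuity of the energy on open sets, $|\nabla f|\le1$ on the tangent cone. The Sobolev-to-Lipschitz property then gives $d_\kappa\le d_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:conformal}]
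Combine Theorems \ref{thm:ahlfors} and \ref{thm:good} with Propositions \ref{prop:chart} and \ref{prop:cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:metric}]
Part (2) is Proposition \ref{prop:cone}. Part (3) follows because $-\Delta_0\psi$ is a locally finite measure. The comparison of $\m$ with $\HH$ follows from Theorem \ref{thm:ahlfors}.

It remains to find the biLipschitz chart. For $z,z'\in\C$, let $d_0(z,z')$ be the infimum of $\int e^{\psi_0}|\mathrm dz|$ over polygonal paths joining them. By Reshetnyak's theory \cite{Resh}, $(\C,d_0)$ is a complete surface with the usual topology and with curvature measure $\mu$. Since $\mu\ge0$ and $\mu(\C)<2\pi$, it is biLipschitz to $\R^2$ by Bonk--Lang \cite{BL}. We show that $d$ and $d_0$ are comparable near $0$.

A distance function $f$ of $d_0$ satisfies $|Df|\le e^{\psi_0}\le Ce^\phi$ a.e.\ near $0$. Thus $|\nabla f|\le C$, and $d_0\le Cd$ on a smaller neighborhood. A distance function $f$ of $d$ satisfies $|Df|\le Ce^{\psi_0}$ a.e. Hence
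$$|f(z)-f(z')|\le C\int_{[z,z']}e^{\psi_0}$$
for almost every translate of a given segment near $0$. The right-hand side is continuous under translations. Indeed, $\psi_0$ varies continuously in $L^1$ of the segment, while $e^{p\psi_0}$ has bounded integral for some $p>1$, by Jensen's inequality and $\mu(\C)<2\pi$. So the inequality holds on every segment near $0$, and $d\le Cd_0$ on a smaller neighborhood.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:GB}]
The Hausdorff dimension is $2$ by Theorem \ref{main:metric}(1). The transition maps between our charts are $1$-quasiconformal, so they define a conformal structure on $X$. Write $\m$ as $e^{2u}$ times the area of a smooth metric in this conformal class. We see that the measures $-\Delta_0\psi$ patch together, and that their total mass is $2\pi\chi(X)$ by the Gauss--Bonnet theorem. The right-hand side of \eqref{eq:main} has no atoms, so the inequality follows from Theorem \ref{main:conformal}.
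\end{proof}

\end{document}
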